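\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb, hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\ep}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal Regularity In The Degenerate Weyl Problem]
{Optimal Regularity In The Degenerate Weyl Problem In Hyperbolic And Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study convex isometric embeddings into $\HH^3$ of metrics on $S^2$ with Gauss curvature $K\geq-1$. If $K$ has H\"older regularity of order $s\in(0,2]$, we prove that the embedding is $C^{1,s/2}$, and that this exponent is sharp. If the metric is real analytic, we prove that the embedding is $C^{2,\alpha}$ for some $\alpha>0$, and that no $\alpha$ works for all analytic metrics. Nothing is assumed about the set $\{K=-1\}$. The same results hold in $\R^3$ for $K\geq0$.
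\end{abstract}

\maketitle

\section{Introduction}\label{Int}

Weyl asked in 1916 whether a positively curved metric $g$ on $S^2$ is always induced by a $C^2$ embedding into $\R^3$. The answer is yes: this was shown by Lewy for analytic metrics, by Nirenberg \cite{Ni53} for $g\in C^4$, and by Heinz \cite{He62} for $g\in C^3$. Alexandrov \cite{Al48} and Pogorelov \cite{Po73} found another solution, which also applies in $\HH^3$ when the Gauss curvature satisfies $K>-1$. In these nondegenerate cases Dini continuous second derivatives of $g$ are enough, see Lu \cite{Lu16}.

When $K$ may touch the curvature of the ambient space, the underlying Monge--Amp\`ere equation degenerates. After work of Iaia \cite{Ia92}, Guan and Li \cite{GL94} and Hong and Zuily \cite{HZ95} obtained a $C^{1,1}$ embedding into $\R^3$ for $g\in C^4$ with $K\geq0$. Chang and Xiao \cite{CX12} obtained a $C^{1,1}$ embedding into $\HH^3$ for $g\in C^4$ with $K>-1$ outside a finite set. Lin and Wang \cite{LW15} treated all smooth metrics with $K\geq-1$, and Guan and Lu \cite{GLu17} extended the estimate to warped products. These mean curvature estimates use four derivatives of $g$. For $g\in C^{2,1}$ there is a conditional result of Li and Su \cite{LS26}, which assumes a pinching of the principal curvatures of approximating surfaces.

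Guan and Li also asked which smooth metrics with $K\geq0$ have a $C^{2,\alpha}$, or even a $C^{2,1}$, embedding. Analytic metrics need not have a $C^3$ embedding \cite{Ia92}. Building on Guan and Sawyer \cite{GS09} and on Daskalopoulos and Savin \cite{DS09}, Li and Su \cite{LS26} obtained a $C^{2,1}$ embedding when $K$ has finitely many zeros, each with positive definite Hessian. In the other direction, Jiang and Shi \cite{JS26} have just constructed a smooth metric with $K\geq0$ and no $C^2$ embedding into $\R^3$.

In this paper we find the optimal regularity below four derivatives, and we show that every analytic metric has a $C^{2,\alpha}$ embedding. Throughout, $\MM$ is $\HH^3$ or $\R^3$, and $K_0\in\{-1,0\}$ is its curvature. A \emph{convex embedding} of $(S^2,g)$ is a length preserving homeomorphism onto the boundary of a compact convex subset of $\MM$ with nonempty interior. We write $\Lambda^s=C^{0,s}$ for $0<s\leq1$ and $\Lambda^s=C^{1,s-1}$ for $1<s\leq2$. Our results are as follows.

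\begin{theorem}\label{T1}
Let $g$ be a $C^2$ metric on $S^2$ with $K\geq K_0$ and $K\in\Lambda^s$, where $0<s\leq2$. Then $(S^2,g)$ has a convex embedding into $\MM$, and every convex embedding is of class $C^{1,s/2}$. In particular, for $0<\theta\leq1$ the embedding $X$ satisfies
\[g\in C^{2,\theta}\ \Rightarrow\ X\in C^{1,\theta/2},\qquad
g\in C^{3,\theta}\ \Rightarrow\ X\in C^{1,(1+\theta)/2}.\]
\end{theorem}

The endpoint $s=2$ contains the $C^{1,1}$ theorems for $\HH^3$ and $\R^3$ quoted above. Next we go beyond $C^{1,1}$.

\begin{theorem}\label{T2}
Let $g$ be a smooth metric on $S^2$ with $K\geq K_0$. Suppose that either\\
(1) $g$ is real analytic, or\\
(2) the restriction of $K-K_0$ to each geodesic has no zero of infinite order.\\
Then the convex embedding of $(S^2,g)$ into $\MM$ is of class $C^{2,\alpha}$ for some $\alpha>0$.
\end{theorem}

In both cases $K-K_0$ may vanish along curves. Some hypothesis is needed: in the example of \cite{JS26}, $K$ has a single zero, which is of infinite order along one geodesic. The exponents in both theorems cannot be improved.

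\begin{theorem}\label{T3}
(1) Let $0<s<2$ and $s/2<\sigma\leq1$. There is a metric on $S^2$ with second derivatives in $\Lambda^s$, and with $K>K_0$ except at one point, which has no $C^{1,\sigma}$ convex embedding into $\MM$.\\
(2) Let $0<\alpha<1$. There is a real analytic metric on $S^2$, with $K>K_0$ except at two points, which has no $C^{2,\alpha}$ convex embedding into $\MM$.
\end{theorem}

Thus $C^{3,1}$ is the exact threshold in the H\"older scale for a $C^{1,1}$ embedding, and the $C^{2,1}$ conclusion of \cite{LS26} does not extend to all analytic metrics.

The paper is arranged as follows. Section \ref{mod} derives the equation in the projective model. Section \ref{sde} proves Theorem \ref{T1} by a maximum principle for second differences. Section \ref{tde} proves Theorem \ref{T2} by estimating third differences, and Section \ref{exa} constructs the examples. The letters $c,C$ denote positive constants which may change from line to line, and $A\approx B$ means $cB\leq A\leq CB$.

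\section{Convex surfaces in the projective model}\label{mod}

\subsection{Classical facts}
We use three results on general convex surfaces in $\MM$.

(A) A metric on $S^2$ of curvature at least $K_0$ is realized by the boundary of a compact convex body or by a doubly covered convex plane domain \cite{Al48}.

(B) If convex surfaces converge to a nondegenerate convex surface, then their intrinsic metrics converge locally uniformly, and their area measures and intrinsic curvature measures converge weakly \cite{Al48, AZ67}.

(C) An intrinsic isometry between the boundaries of two compact convex bodies extends to an isometry of $\MM$ (\cite{Po73}; for $\HH^3$ see also \cite{Mi80}).

For a $C^2$ metric the second case of (A) does not occur, since it would give $K=K_0\leq0$ on a dense set, contrary to the Gauss--Bonnet formula. So a convex embedding $X$ exists, and it is unique up to congruence. In this section and the next, $g$ is as in Theorem \ref{T1}, and
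\[\kappa=K-K_0\geq0,\qquad \sigma=s/2.\]
Standard facts on Alexandrov solutions of the Monge--Amp\`ere equation can be found in \cite{Fi17}.

\subsection{The equation of a graph}
Identify $\MM$ with $\{Y\in\R^3:\lambda>0\}$, where $\lambda=1+K_0|Y|^2$, with the metric $\lambda^{-1}|dY|^2-K_0\lambda^{-2}(Y\cdot dY)^2$. Geodesics are straight segments, so convexity has its Euclidean meaning. After a rotation the surface is locally the graph of a Lipschitz convex function $u$. Put
\[\xi(x)=X^{-1}(x,u(x)),\qquad f=\kappa\circ\xi.\]
The map $\xi$ is locally bi-Lipschitz. Define
\[a(x,v,p)=\frac{1+|p|^2+K_0(x\cdot p-v)^2}{1+K_0(|x|^2+v^2)}.\]
This function is smooth and positive. It is important that it is strictly convex in $p$:
\be\label{app}
D^2_pa=2\lambda^{-1}(I+K_0\,x\otimes x)>0.
\ee
A smooth graph has area element $\lambda^{-1}a^{1/2}dx$ and second fundamental form $\lambda^{-1}a^{-1/2}D^2u$, where $a=a(x,u,Du)$. Its Gauss equation is therefore
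\be\label{MA}
\det D^2u=f\,a(x,u,Du)^2.
\ee
The next lemma is essentially due to Alexandrov \cite{Al42}.

\begin{lemma}\label{LC1}
The surface is $C^1$, and \eqref{MA} holds in the Alexandrov sense. Moreover, $u$ is $C^2$ on $\{f>0\}$.
\end{lemma}

\begin{proof}
On the graphs of the mollifications $u_j$ of $u$ we have $\kappa_j\,dA_j=\lambda_j^{-1}a_j^{-3/2}\det D^2u_j\,dx$. By (B), the Monge--Amp\`ere measure of $u$ has locally bounded density.

Suppose that two support planes pass through one point of the surface. Their common line meets the surface in a compact segment, possibly a point. Write the surface as a graph near an endpoint. After an affine change of $x$ and subtraction of an affine function,
\[u(0)=0,\qquad u\geq\gamma|x_2|\ \text{ with }\gamma>0,\qquad m:=u(d,0)>0\ \text{ for small }d>0.\]
Let $L$ be the Lipschitz constant of $u$ and $\theta=\gamma/(2L+2\gamma)$. Then
\[u(d,x_2)\geq\theta(m-L|x_2|)+(1-\theta)\gamma|x_2|=\theta m+\gamma|x_2|/2.\]
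If $0<p_1<\theta m/d$ and $|p_2|<\gamma/2$, the convex set $\{u\leq p\cdot x\}$ contains $0$ and misses the line $x_1=d$. It therefore lies in $[0,d]\times[-2\theta m/\gamma,2\theta m/\gamma]$, and $p$ is a subgradient at a point of this rectangle. Comparing areas gives $\gamma^2\leq Cd^2$, which is false for small $d$.

Hence $u\in C^1$, so $Du_j\to Du$ locally uniformly, and (B) gives \eqref{MA}. Where $f>0$, the function $u$ is strictly convex because the dimension is two, and $Du$ is H\"older continuous by \cite{Ca91}. Then the right side of \eqref{MA} is H\"older continuous, and $u\in C^2$ by \cite{Ca90}.
\end{proof}

Given a point of the surface, we now move it to the origin and make its tangent plane horizontal. Since the normal is continuous, a neighborhood of the whole contact set with this plane is a graph. Thus $u\geq0=u(0)$, and for some $\eta>0$ the set
\be\label{cap}
\Omega=\{u<4\eta\}
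\ee
has compact closure in the domain of $u$.

\subsection{Intrinsic functions in graph coordinates}
For $x,y\in\Omega$, $0\leq t\leq1$ and $z=(1-t)x+ty$, write
\[[v]=(1-t)v(x)+tv(y)-v(z).\]

\begin{lemma}\label{Lint}
If $\varphi\in\Lambda^s(S^2)$ with $0<s\leq2$, then $|[\varphi\circ\xi]|\leq C(|x-y|^s+[u])$.
\end{lemma}

\begin{proof}
Since $\xi$ is Lipschitz, we may assume that $s>1$ and that $|x-y|$ is small. Let $q=\xi(z')$ be close to $\xi(z)$. Let $\psi_j$ be half the squared distance from $z'$ in the metric $g_j$ of the graph of $u_j$. Since $g_j$ has curvature at least $-1$, we have $\nabla^2\psi_j\leq Cg_j$ near $z$ in the barrier sense.

For a unit vector $e$, the vector $\Gamma^k_{il}(g_j)e^ie^l\partial_k$ is the tangential part of the acceleration in $\MM$ of the curve $t\mapsto(x+te,u_j(x+te))$. Its length is at most $C(1+\partial_{ee}u_j)$. Hence $\psi_j-C(u_j+|\cdot|^2)$ is concave on a ball of fixed radius about $z$. In the limit, $\psi=\frac12d_g(q,\cdot)^2$ satisfies
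\[[\psi\circ\xi]\leq C(|x-y|^2+[u]).\]
Take $q=\exp_{\xi(z)}(\mp\ep_0\nabla\varphi)$ with $\ep_0>0$ small and fixed. Then $\pm\ep_0\varphi-\psi$ has a critical point at $\xi(z)$ and is uniformly bounded in $\Lambda^s$ near it. So $|[(\pm\ep_0\varphi-\psi)\circ\xi]|\leq C|x-y|^s$. The two signs give the lemma.
\end{proof}

We also need
\be\label{root}
|\sqrt{f(x)}-\sqrt{f(y)}|\leq C|x-y|^{\sigma}.
\ee
This is clear for $s\leq1$. For $s>1$, Taylor's formula gives $0\leq\kappa-t|\nabla\kappa|+Ct^s$ for all $t>0$. Hence $|\nabla\kappa|\leq C\kappa^{1-1/s}$, so $\kappa^{1/s}$ is Lipschitz, and \eqref{root} follows.

\section{A second difference estimate}\label{sde}

We apply the maximum principle to a function of three collinear points, in the manner of Korevaar \cite{Ko83} and Ishii and Lions \cite{IL90}. The length of the chord is scaled by a cutoff function, which plays the part of the weight in Pogorelov's interior estimate.

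\begin{lemma}\label{Lmain}
There are $c,C>0$ such that
\[0\leq u(z+v)+u(z-v)-2u(z)\leq C|v|^{1+\sigma}\quad\text{if } u(z)\leq\eta \text{ and } |v|\leq c.\]
\end{lemma}

\begin{proof}
Fix $\delta>0$ with $\delta|z|^2\leq2\eta$ on $\Omega$, and let
\[\zeta(z)=2\eta-u(z)+\tfrac{\delta}{2}|z|^2,\qquad z\in\Omega.\]
The set $\{\zeta\geq0\}$ is compact, and $\zeta\geq\eta$ where $u\leq\eta$. Fix $\rho_0\in(0,1]$ such that $\rho_0|D\zeta|\leq1/2$ and $z+\zeta(z)h\in\Omega$ whenever $\zeta(z)\geq0$ and $|h|\leq\rho_0$. For $\ep>0$ put
\[\omega(\rho)=\rho^{1+\sigma}+\ep\rho,\qquad\phi(t)=1+t(1-t).\]
For $\zeta(z)>0$, $0<|h|\leq\rho_0$ and $0<t<1$, consider
\[Q(z,h,t)=\frac{[u]}{\zeta(z)\phi(t)\omega(|h|)},\qquad x=z-t\zeta(z)h,\quad y=z+(1-t)\zeta(z)h.\]
It suffices to bound $M=\sup Q$ independently of $\ep$, since we can then let $\ep\to0$ and take $t=1/2$. No constant below depends on $\ep$.

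By convexity $[u]\leq t(1-t)(Du(y)-Du(x))\cdot(y-x)$, so
\be\label{Qb}
Q\leq\frac{t(1-t)|Du(y)-Du(x)|}{|h|^\sigma+\ep}.
\ee
Since $u\in C^1$, $Q$ tends to zero when $\zeta(z)$, $|h|$ or $t(1-t)$ does. We may assume that $M$ is large, and then it is attained at some $(z,h,t)$. Put $\rho=|h|$ and $e=h/\rho$. By \eqref{Qb}, $M\rho^\sigma\leq C$. So $\rho$ is small, and in particular $\rho<\rho_0$.

The subscripts $0,1,2$ denote values at $z,x,y$. Thus $p_i$, $f_i$, $a_i$ are the values of $Du$, $f$, $a(\cdot,u,Du)$. A bar denotes the mean over the two ends, as in $\bar p=(1-t)p_1+tp_2$. Set
\[\tau=t(1-t),\qquad\mu=M\phi\,(\rho\omega'-\omega)=\sigma M\phi\rho^{1+\sigma}.\]
Then $0<\mu\leq C$ and $\mu+[u]\leq CM\omega$. Varying the length of $h$ gives $\tau(p_2-p_1)\cdot h=M\phi\rho\omega'$, that is,
\be\label{hvar}
\tau(p_2-p_1)\cdot h-M\phi\omega=\mu.
\ee

\emph{Step 1. Variation of $z$.} If $v_1,v_2\leq u$ touch $u$ at $x$ and $y$ respectively, then
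\be\label{Phi}
z'\mapsto(1-t)v_1\big(z'-t\zeta(z')h\big)+tv_2\big(z'+(1-t)\zeta(z')h\big)-u(z')-M\phi\omega\,\zeta(z')
\ee
has a local maximum at $z$. First let $v_1,v_2$ be the tangent planes. By \eqref{hvar}, the function \eqref{Phi} is then $\mu\zeta-u$ plus an affine function. Hence $u$ is touched from below at $z$ by a paraboloid with Hessian $\delta\mu(1+\mu)^{-1}I$. Since $u$ is also a viscosity solution of \eqref{MA}, this forces $f_0>0$. By Lemma \ref{LC1}, $u$ is $C^2$ near $z$.

Now take $v_i=u$ if $f_i>0$, and keep the tangent plane if $f_i=0$. In both cases $v_i$ is $C^2$ near the contact point, and its Hessian $A_i\geq0$ there has determinant $f_ia_i^2$. Put
\[P_1=I-t\,h\otimes D\zeta,\qquad P_2=I+(1-t)\,h\otimes D\zeta,\qquad \theta=h\cdot D\zeta.\]
We differentiate \eqref{Phi} once and twice, using \eqref{hvar} and $D^2\zeta=\delta I-D^2u$, and obtain
\be\label{first}
\bar p-p_0=-\mu D\zeta,
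\ee
\[N:=(1+\mu)D^2u(z)\geq\delta\mu I+(1-t)P_1^TA_1P_1+tP_2^TA_2P_2.\]
Let $r_i=\sqrt{f_i}$ and $b_i=a_i\det P_i$, so that $b_1=(1-t\theta)a_1$ and $b_2=(1+(1-t)\theta)a_2$ are positive. By the concavity of $\det^{1/2}$,
\be\label{det}
\big(\overline{rb}\big)^2\leq\det(N-\delta\mu I)\leq(1+\mu)^2f_0a_0^2-\delta\mu\,\lambda_{\max}(N).
\ee

\emph{Step 2. Variation of $t$.} Keep $x,y$ fixed, put $d=|x-y|=\zeta\rho$, and let $z=(1-t)x+ty$ move with $t$. Let
\[E(t)=d^{1+\sigma}\zeta(z)^{-\sigma}+\ep d.\]
Then $M\phi E-[u]$ has a local minimum at the given $t$. At this point $E=\zeta\omega$, $|\zeta'|\leq C\zeta\rho$ and $\zeta''=d^2(\delta-u_{ee})$. Therefore
\[|E'|\leq C\rho E,\qquad E''\leq C\rho^2E+\sigma\rho^{1+\sigma}d^2u_{ee}.\]
Since $\phi''=-2$ and $[u]''=-d^2u_{ee}$, we get $(1+\mu)d^2u_{ee}\geq(2-C\rho)ME\geq ME$. Thus $\lambda_{\max}(N)\geq M\omega/(\zeta\rho^2)$, and
\be\label{gain}
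\delta\mu\,\lambda_{\max}(N)\geq cM^2\rho^{\sigma-1}\omega.
\ee

\emph{Step 3. The right side of the equation.} Let $q=|p_2-p_1|$ and $\mathcal E=\rho^{2\sigma}+M\omega$. By \eqref{first}, the mean of $(x,u(x),p_1)$ and $(y,u(y),p_2)$ differs from $(z,u(z),p_0)$ by at most $[u]+C\mu\leq C\mathcal E$. Taylor's formula and \eqref{app} then give $\bar a\geq a_0+c\tau q^2-C\mathcal E$. We also have $|\theta|\leq C\rho$ and $|a_2-a_1|+|b_2-b_1|\leq C(q+\rho)$. So, with a smaller $c$,
\[\bar b=\bar a+\tau\theta(a_2-a_1)\geq a_0+c\tau q^2-C\mathcal E.\]
Now $\overline{rb}=\bar r\,\bar b+\tau(r_2-r_1)(b_2-b_1)$, and $|r_2-r_1|\leq C\rho^\sigma$ by \eqref{root}. Using $\bar b^2\geq a_0^2+2a_0(\bar b-a_0)$, we find
\[\big(\overline{rb}\big)^2\geq\bar r^2a_0^2+c\tau\bar r^2q^2-C\tau\bar rq\rho^\sigma-C\mathcal E\geq\bar r^2a_0^2-C\mathcal E.\]
By Lemma \ref{Lint}, $\bar r^2=\bar f-\tau(r_2-r_1)^2\geq f_0-C\mathcal E$. Inserting these bounds and \eqref{gain} into \eqref{det} gives
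\[cM^2\rho^{\sigma-1}\omega\leq C(\rho^{2\sigma}+M\omega)\leq C(1+M)\rho^{\sigma-1}\omega.\]
Hence $M\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
A continuous function whose second differences are $O(|v|^{1+\sigma})$, with $0<\sigma\leq1$, is locally $C^{1,\sigma}$. So $u\in C^{1,\sigma}$ near $0$. Lemma \ref{Lint}, applied with exponent $2$ to smooth coordinate functions on $S^2$, shows that the second differences of $\xi$ obey the same bound. Thus $\xi\in C^{1,\sigma}$. Since $\xi$ is bi-Lipschitz, $\xi^{-1}$ is $C^{1,\sigma}$, and so is $X=(\xi^{-1},u\circ\xi^{-1})$. The base point was arbitrary.
\end{proof}

\section{Proof of Theorem 1.2}\label{tde}

\subsection{The curvature along geodesics}
Let $\mathcal X$ be the geodesic vector field on the unit tangent bundle. All that we use from hypotheses (1) and (2) is that, for some $n$ and $A$,
\be\label{type}
|\mathcal X^{n+1}\kappa|\leq A\sum_{j=0}^n|\mathcal X^j\kappa|.
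\ee
In case (2) the sum is positive everywhere for large $n$, by compactness. In case (1) the ring of analytic germs at a point is Noetherian. So near that point $\mathcal X^{n+1}\kappa=\sum_{j\leq n}c_j\mathcal X^j\kappa$ for some $n$ and analytic $c_j$. Applying $\mathcal X$ gives such a relation for every larger $n$, and \eqref{type} follows by compactness.

Let $I$ be a geodesic segment of length $l\leq1$, and let $E\subset I$ have measure at least $\theta l$. Let $\varphi$ be $\kappa|_I$ rescaled to $[0,1]$. By \eqref{type}, $\varphi$ differs in $C^n$ from its Taylor polynomial of degree $n$ by at most $Cl\|\varphi\|_{C^n}$. The Remez inequality for polynomials then gives $\|\varphi\|_{C^n}\leq C_\theta(\sup_E\kappa+l\|\varphi\|_{C^n})$. Hence there is $l_\theta>0$ such that
\be\label{remez}
\sup_I\kappa\leq C_\theta\sup_E\kappa\qquad\text{if } l\leq l_\theta.
\ee

\subsection{The shape of sections}
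By Theorem \ref{T1}, $u$ and $\xi$ are $C^{1,1}$ on $\overline\Omega$. By \eqref{root},
\[\det D^2u=k^2,\qquad\text{where } k=\sqrt f\,a(\cdot,u,Du)\text{ is Lipschitz}.\]
A \emph{section} is a nonempty set $S=\{u<\ell\}\Subset\Omega$ with $\ell$ affine. Its \emph{height} is $\tau=\max(\ell-u)$.

\begin{lemma}\label{Lsec}
For each $\theta\in(0,1]$ there are $d_\theta,c_\theta>0$ with the following property. If $S$ is a section with $\diam S\leq d_\theta$, and $E\subset S$ has area $|E|\geq\theta|S|$, then
\[c_\theta\frac{\tau}{|S|}\leq\sup_Ek\leq\sup_Sk\leq C\frac{\tau}{|S|}.\]
\end{lemma}

\begin{proof}
We first show that segments in $S$ are very close to geodesics. Let $J=\{x+te:0\leq t\leq l\}\subset\overline S$. Let $I$ be the geodesic of $g$ joining the ends of $\xi(J)$, and let $\nu$ be the signed distance to its prolongation. Then $|\nabla^2\nu|\leq C|\nu|$. Since straight lines are geodesics of $\MM$, the graph over $J$ has curvature at most $Cu_{ee}$ in $\MM$. For almost every $J$, the Gauss formula gives the same bound for the geodesic curvature of $\xi(J)$. So along $\xi(J)$, parametrized by arclength,
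\[|\nu''|\leq C(|\nu|+u_{ee}),\]
and $\nu=0$ at both ends. By Green's formula on an interval,
\[\max|\nu|\leq Cl^2\max|\nu|+C\int_0^l\min(t,l-t)\,u_{ee}\,dt.\]
The integral equals $u(x)+u(x+le)-2u(x+le/2)\leq2\tau$. Thus $|\nu|\leq C\tau$ and $|\nu'|\leq Cl$ when $\diam S$ is small. By continuity these two bounds hold for every $J$. The nearest point projection of $\xi(J)$ onto $I$ is therefore uniformly bi-Lipschitz, and it moves points by at most $C\tau$.

Let $x$ be a maximum point of $k$ on $\overline S$. Polar coordinates at $x$ give a chord $J$ starting at $x$ on which $E$ has relative length at least $\theta/2$. Since $\sqrt\kappa$ is Lipschitz, \eqref{remez} yields
\[\sup_Sk\leq C_\theta\big(\sup_Ek+\tau\big).\]
Alexandrov's estimate $\tau^2\leq C|S|\int_Sk^2$ gives $\tau\leq C|S|\sup_Sk$. So for small $d_\theta$ the term $\tau$ can be absorbed, and
\[c\tau/|S|\leq\sup_Sk\leq C_\theta\sup_Ek.\]
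Finally, let $S'$ be the dilation of $S$ by $1/2$ about its centroid. The interior gradient bound for convex functions gives $\int_{S'}k^2\leq C\tau^2/|S|$. So $k\leq C\tau/|S|$ on half of $S'$, and the last display with $\theta=1/8$ gives the upper bound.
\end{proof}

We can now use Caffarelli's arguments for doubling measures \cite{Ca91}. Let $\ell_z$ be the tangent function of $u$ at $z$, and let $S_\tau(z)=\{u<\ell_z+\tau\}$.

\begin{lemma}\label{Lshape}
There are $\beta,\tau_0>0$ such that, for $z$ near $0$ and $\tau\leq\tau_0$, the section $S=S_\tau(z)$ satisfies
\[z+c(S-S)\subset S,\qquad\diam S\leq C\tau^\beta.\]
\end{lemma}

\begin{proof}
Let $S=\{u<\ell\}$ be any section of small diameter. Normalize $S$ by John's lemma and divide $u-\ell$ by the height. By Lemma \ref{Lsec} the new function has bounded Hessian determinant. Alexandrov's maximum principle then keeps the set where it is at most $-1/2$ a fixed distance from the boundary. That is,
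\be\label{inner}
\{\ell-u\geq\tau/2\}+c(S-S)\subset S.
\ee

Suppose that the compact convex set $\Gamma=\{u=0\}$ is not a point. Choose coordinates in which $0$ is an exposed point, with $\Gamma\setminus\{0\}\subset\{x_1<0\}$. Fix a small $d>0$ and $x'\in\Gamma$ with $x_1'=-d/2$. For small $\ep$, the section $\{u<\ep(x_1+d)\}$ has small diameter and height at most $2\ep d$, and it contains $0$ and $x'$. By \eqref{inner} it contains $-cx'$. Letting $\ep\to0$ gives $-cx'\in\Gamma$, a contradiction.

So $\Gamma$ is a point, and $S_\tau(z)$ has small diameter when $|z|$ and $\tau$ are small. Now \eqref{inner} gives the first claim. It also gives $\diam S_{\tau/2}(z)\leq(1-2c)\diam S_\tau(z)$, and the second claim follows by iteration.
\end{proof}

\subsection{A third difference estimate}
From now on $(x,y)$ denote coordinates in the plane. By Lemma \ref{Lshape} there is an affine map $T$ with $T(0)=z$ such that $D=T^{-1}S_\tau(z)$ satisfies $B_c\subset D\subset B_C$. For any such $T$, put
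\be\label{norm}
U=\tau^{-1}(u-\ell_z)\circ T,\qquad\tilde k=\tau^{-1}|\det T|\,k\circ T.
\ee
Then $U\geq0=U(0)$, $U=1$ on $\partial D$, and $\det D^2U=\tilde k^2\leq C$. The next lemma uses the partial Legendre transform, as do \cite{GS09, DS09}.

\begin{lemma}\label{Lmodel}
There are $\ep_0,c,C>0$ such that the following holds when $|z|$ and $\tau$ are small. Suppose that $\tilde k$ oscillates by at most $\ep\in(0,\ep_0]$ on each vertical chord of $D$. Then there is a smooth function $V$ on $[-c,c]$ with
\[|U(0,y)-V(y)|\leq C\ep,\qquad V''\geq c,\qquad|V'''|\leq C.\]
\end{lemma}

\begin{proof}
Restrict $\tilde k$ to a segment joining a leftmost and a rightmost point of $\overline D$. Approximating this function of $x$, we find a smooth $q(x)>0$ with $|\sqrt q-\tilde k|\leq3\ep$ on $D$. Let $v$ be the convex solution of
\[\det D^2v=q(x)\ \text{ in }D,\qquad v=1\ \text{ on }\partial D.\]
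It is smooth in $D$. Adding $2\ep(x^2+y^2-C^2)$ to a convex function raises $\det^{1/2}D^2$ by at least $4\ep$. So the comparison principle gives $|U-v|\leq C\ep$. We take $V(y)=v(0,y)$.

Let $p=v_y$ and $v^*(x,p)=py-v$. Then
\[\mathcal Lv^*:=v^*_{xx}+q(x)v^*_{pp}=0.\]
The functions $h_j=\partial_p^jv^*$ solve the same equation, and
\be\label{leg}
v_{yy}=1/h_2,\qquad v_{yyy}=-h_3/h_2^3.
\ee

\emph{Step 1. A lower bound for $h_2$.} This is a form of Pogorelov's estimate. By Alexandrov's maximum principle, $\{v<1/2\}$ stays a fixed distance from $\partial D$, so $|p|\leq C$ on this set. Let $B$ be the supremum of $(1+p^2)(1+3p^2)$ there. The function $Z=\frac12-v=\frac12+v^*-pv^*_p$ satisfies $Z_p=-ph_2$ and $\mathcal LZ=-2qh_2$. Hence
\[\mathcal L\big((1+p^2)Z-Bh_2\big)=2q\big(Z-(1+3p^2)h_2\big).\]
The right side is positive wherever $(1+p^2)Z>Bh_2$. By the maximum principle $Z\leq Bh_2$, and so
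\be\label{pog}
v_{yy}\leq4B\quad\text{on }\{v\leq1/4\}.
\ee

By the convexity of $U$, we have $v\leq1/8$ on a fixed ball about $0$. For $|x|\leq c$, it follows that $v_y\geq c$ at the top and $v_y\leq-c$ at the bottom of the vertical chord of $\{v\leq1/4\}$. Thus the image of this set in the $(x,p)$-plane contains a fixed square $[-2r,2r]^2$, on which $|v^*|\leq C$. We take $r$ so small that also $[-2r,2r]^2\subset D$. From $v\geq v(0)-C\ep$ and \eqref{pog} we get $|v_y(0)|\leq C\sqrt\ep$. So for small $\ep_0$ and $c$,
\be\label{range}
|v_y(0,y)|\leq r\quad\text{when }|y|\leq c.
\ee

\emph{Step 2. Upper bounds for $h_2$ and $h_3$.} Let $I\subset[-2r,2r]$ be an interval of length $r/5$. On a subset $I'$ of at least half its length, $q$ is at most twice its mean over $I$. Lemma \ref{Lsec}, applied to $T(I'\times[-r,r])$, shows for small $\ep_0$ that
\be\label{mass}
\int_Iq\,dx\geq c.
\ee
Let $Q_j$ be the square centered at $0$ with half side $2r-jr/5$, for $0\leq j\leq5$. By \eqref{mass} there is a Lipschitz cutoff $\chi=\chi_1(x)\chi_2(p)$, equal to $1$ on $Q_{j+1}$ and supported in $Q_j$, with $|\chi_1'|\leq Cq$. Then $\chi_x^2+q\chi_p^2\leq Cq$. Multiplying $\mathcal Lh_j=0$ by $\chi^2h_j$ and integrating gives
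\[\int_{Q_{j+1}}\big((\partial_xh_j)^2+qh_{j+1}^2\big)\leq C\int_{Q_j}qh_j^2,\qquad0\leq j\leq4.\]
By induction all these integrals are bounded. By \eqref{mass} again,
\[h_j(0,p)^2\leq C\int_{-r}^r\big((\partial_xh_j)^2+qh_j^2\big)\,dx.\]
So $h_2,h_3,h_4$ are bounded in $L^2$ on $\{0\}\times[-r,r]$, and therefore $|h_2|+|h_3|\leq C$ on this segment. The lemma follows from \eqref{leg}, \eqref{pog} and \eqref{range}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $z$ be near $0$, let $e$ be a unit vector, and let $h>0$ be small. Choose $\tau$ so that the chord of $S=S_\tau(z)$ through $z$ in the direction $e$ has length
\[w=h^{3/(3+2\beta)}.\]
Since $u\in C^{1,1}$, we have $\tau\leq Cw^2$. Hence $|S|\leq Cw\diam S\leq Cw^{1+2\beta}$ by Lemma \ref{Lshape}. Composing $T$ with a rotation, we may assume that $T(0,y)=z+w'ye$ with $w'\approx w$. Since $k$ is Lipschitz, $\tilde k$ oscillates by at most $\ep=Cw|S|/\tau$ on vertical chords.

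Let $\delta^3u=u(z+3he)-3u(z+2he)+3u(z+he)-u(z)$. Then
\[|\delta^3u|\leq C\tau\Big(\frac{h^3}{w^3}+\ep\Big).\]
This follows from Lemma \ref{Lmodel} if $\ep\leq\ep_0$, and from $0\leq U\leq1$ otherwise. Therefore
\[|\delta^3u|\leq C\Big(\frac{h^3}{w}+w^{2+2\beta}\Big)\leq Ch^{2+\alpha},\qquad\alpha=\frac{2\beta}{3+2\beta}.\]
By the characterization of H\"older spaces by differences \cite{Tr83}, $u\in C^{2,\alpha}$ near $0$. The metric $G=\xi^*g$ of the graph is then $C^{1,\alpha}$. The identity
\[\partial_{ij}\xi^m=\Gamma^l_{ij}(G)\,\partial_l\xi^m-\big(\Gamma^m_{ab}(g)\circ\xi\big)\,\partial_i\xi^a\partial_j\xi^b\]
holds almost everywhere, and shows that $\xi\in C^{2,\alpha}$. So $X\in C^{2,\alpha}$ near the chosen point. Finitely many such neighborhoods cover $S^2$.
\end{proof}

\begin{remark}\label{unif}
The constants in Sections \ref{sde} and \ref{tde} depend only on the following data: bounds for $g$ and finitely many of its derivatives, the numbers $n,A$ in \eqref{type}, the number $\eta$ in \eqref{cap}, and bounds for $u$, $Du$ and $1/\lambda$ on a neighborhood of $\overline\Omega$ of given size. In addition, $\tau_0$ and $|z|$ must be so small that $S_{\tau_0}(z)$ has diameter below a threshold fixed by these data. In particular, the modulus of continuity of $Du$ does not enter.
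\end{remark}

\section{Proof of Theorem 1.3}\label{exa}

\subsection{Metrics of finite smoothness}
We use a quasi-homogeneous function, as in Wang's examples for the Monge--Amp\`ere equation \cite{Wa95}. Increasing $s$ slightly, we may assume $s\neq1$. Choose $\gamma\in(s/2,\sigma)$ and an integer $m$ with $2\gamma-2/m\geq s$. Let
\[R=(x^{2m}+y^2)^{1/2},\qquad u=R^{1+\gamma}+(x^2+y^2)^m.\]
The function $R$ is convex. So $u$ is convex, and away from $0$ it is smooth with $D^2u>0$. Near $0$, scaling gives $|\partial_x^i\partial_y^ju|\leq C_{ij}R^{1+\gamma-i/m-j}$. Hence $f=a^{-2}\det D^2u$ satisfies
\[|D^jf|\leq CR^{2\gamma-2/m-j}\leq CR^{s-j},\qquad j=0,1,2.\]
Since $R$ is Lipschitz, it follows that $f\in\Lambda^s$ near $0$, with $f(0)=0$.

Let $\eta$ be small. Let $\Sigma$ be the zero set of a regularized maximum of $u(Y_1,Y_2)-Y_3$ and $|Y|^2-\eta^2$, which equals the maximum where the two differ by more than $\eta^2/2$. Then $\Sigma$ is a closed convex surface. It agrees with the graph of $u$ near $0$, and away from $0$ it is smooth with $K>K_0$.

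The induced metric is $C^{0,\gamma}$ in graph coordinates. By the Korn--Lichtenstein theorem it has isothermal coordinates of class $C^{1,\gamma}$, which are smooth away from $0$. We give $\Sigma$ the smooth structure of these coordinates. In them $K=K_0+f\in\Lambda^s$, because $s<1+\gamma$. The conformal factor $e^{2\phi}$ is continuous and positive, and $-\Delta\phi=Ke^{2\phi}$ away from $0$. The singularity is removable, and Schauder theory gives $D^2\phi\in\Lambda^s$.

On the other hand $u(0,y)\approx|y|^{1+\gamma}$, so $\Sigma$ is not a $C^{1,\sigma}$ surface. By (C), every convex embedding of this metric has image congruent to $\Sigma$. This proves (1). \qed

\subsection{Analytic metrics}
We join two symmetric metrics whose embeddings bend in perpendicular directions at a degenerate point. This use of symmetry and connectedness is taken from Jiang and Shi \cite{JS26}. Fix an integer $m>1/\alpha$.

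\emph{Step 1. The family.} Let
\[F_0=y^2+x^2y^2+x^{2m+2},\qquad F_1=x^2+y^4+x^{2m}y^2.\]
Near $0$ both functions are convex, $\det D^2F_i\approx y^2+x^{2m}$, and
\[0\leq\operatorname{cof}(D^2F_i)(DF_i,DF_i)\leq C(y^2+x^{2m}).\]
So for small $\eta$, the surface $\Sigma_i=\{F_i(Y_1,Y_2)+Y_3^2=\eta^2\}$ is closed, convex and analytic, and its extrinsic curvature satisfies $\kappa_i\approx Y_2^2+Y_1^{2m}$.

Map the positive octant of $\Sigma_i$ conformally onto that of the round sphere $(S^2,g_*)\subset\R^3$, with vertices going to the corresponding vertices, and extend by reflection. The metric of $\Sigma_i$ becomes $e^{2\phi_i}g_*$, where $\phi_i$ is analytic and even in each coordinate $\xi_1,\xi_2,\xi_3$. Distances to the mirror curves change by bounded factors, so
\[\varrho_i:=\kappa_ie^{2\phi_i}\approx\xi_2^2+\xi_1^{2m}.\]
For $0\leq t\leq1$, put $\varrho_t=(1-t)\varrho_0+t\varrho_1$ and solve
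\[1-\Delta_{g_*}\phi_t-K_0e^{2\phi_t}=\varrho_t.\]
If $K_0=0$, take $\phi_t=(1-t)\phi_0+t\phi_1$. If $K_0=-1$, the functions $(1-t)\phi_0+t\phi_1\pm C$ are a supersolution and a subsolution. So a solution exists. It is unique by the maximum principle, and smooth in $t$ by the implicit function theorem. In both cases $g_t=e^{2\phi_t}g_*$ is analytic and invariant under the three reflections, and
\be\label{kt}
\kappa_t=\varrho_te^{-2\phi_t}\approx\xi_2^2+\xi_1^{2m}.
\ee
By compactness, \eqref{type} holds with $n=2m$ uniformly in $t$.

\emph{Step 2. A planar point.} Place the convex embedding $X_t$ of $g_t$ in $\{Y_3\geq0\}$, with the south pole at $0$ and the $\xi_1,\xi_2$ directions along the $x,y$ axes. By (C), $X_t$ commutes with the first two reflections. So its graph function $u_t$ is even in $x$ and in $y$, and
\[D^2u_t(0)=\operatorname{diag}(A_t,B_t),\qquad A_tB_t=0,\qquad B_0>0,\quad A_1>0.\]

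We claim that $A_t$ and $B_t$ are continuous. In the projective model, the surfaces $X_t(S^2)$ lie in a fixed compact set and have uniformly bounded Euclidean Gauss curvature. They cannot collapse. Indeed, if the width in some direction is $d$, then the part where the normal line makes an angle at least $\pi/4$ with that direction has area at most $Cd$, while its spherical image has fixed area. By (B), every subsequential limit of $X_t$ as $t\to t_0$ is therefore a convex embedding of $g_{t_0}$, with the same symmetries and the same support plane at $0$. By (C), $u_t\to u_{t_0}$ uniformly near $0$. Since $u_{t_0}$ vanishes only at $0$, Remark \ref{unif} gives a uniform $C^{2,\alpha_0}$ bound for $u_t$ near $0$, for $t$ near $t_0$ and some $\alpha_0>0$. The claim follows.

The sets $\{A_t>0\}$ and $\{B_t>0\}$ are thus open, disjoint and nonempty, so they do not cover $[0,1]$. Fix $t$ with $D^2u_t(0)=0$, and drop it from the notation.

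\emph{Step 3. Failure of $C^{2,\alpha}$.} Suppose that $X\in C^{2,\alpha}$. Then
\be\label{flat}
u(x,y)\leq C(|x|+|y|)^{2+\alpha}.
\ee
For small $\tau$, define $L,w>0$ by $u(L,0)=u(0,w)=\tau$. By symmetry, $T(x,y)=(Lx,wy)$ normalizes $S_\tau(0)$ as in \eqref{norm}. Since $\kappa$ is even in $\xi_2$ and the $C^1$ map $\xi$ commutes with the reflections, \eqref{kt} gives
\[k(x,y)=(c_0+o(1))|y|+O(|x|^m)\quad\text{as }(x,y)\to0,\]
with $c_0>0$. By Lemma \ref{Lsec} and \eqref{flat}, $Lw^2\leq C\tau\leq Cw^{2+\alpha}$. So $L\leq Cw^\alpha$, and $L^m/w\to0$ as $\tau\to0$ because $m\alpha>1$. Consequently
\[\tilde k=\frac{Lw^2}{\tau}\big(c_0|y|+o(1)\big),\]
and the oscillation of $\tilde k$ on horizontal chords tends to zero.

Apply Lemma \ref{Lmodel} with the two variables interchanged. For each fixed small $\theta>0$,
\[2U(\theta,0)=U(\theta,0)+U(-\theta,0)-2U(0,0)\geq c\theta^2-o(1),\]
where $c$ does not depend on $\theta$. Fix $\theta$ with $\theta^{\alpha/2}\leq c/4$. Then
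\[u(\theta L,0)\geq\theta^{2+\alpha/2}u(L,0)>0\]
for all small $L$. Iterating this inequality contradicts \eqref{flat}. So $X\notin C^{2,\alpha}$, and by (C) the same holds for every convex embedding of $g_t$. This proves (2). \qed

\end{document}
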